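# The non-torus set in two degrees of freedom has measure $O(e^{-c/\sqrt\varepsilon})$ for every analytic perturbation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h(y)$ be a real-analytic, iso-energetically non-degenerate Hamiltonian with two degrees of freedom. We prove that for every real-analytic perturbation $\varepsilon f(y,x)$, KAM tori fill the phase space, and each energy level, up to a set of measure $Ce^{-c/\sqrt\varepsilon}$. The constants are uniform in $f$. Earlier exponential bounds required a generic potential and had a small exponent in place of $1/2$. The main new tool is a uniform quantitative non-isochronicity theorem for analytic potential wells.

## 1. Introduction

Write $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $X_r$ be the complex $r$-neighbourhood of $X$. "Real analytic on $X_r$" means holomorphic there and real at real points.

A *KAM torus* is an embedded analytic invariant 2-torus on which the flow is analytically conjugate to a Diophantine linear flow. The *non-torus set* $\mathcal N$ is the complement of the union of all KAM tori. This union is $\sigma$-compact by Montel's theorem, so $\mathcal N$ is a Borel set.

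### Previous results

Classical KAM theory gives $\operatorname{meas}\mathcal N=O(\sqrt\varepsilon)$ for a perturbation of size $\varepsilon$ (see [P]). Arnold, Kozlov and Neishtadt [AKN, Remark 6.17] conjectured that $\operatorname{meas}\mathcal N$ is exponentially small for generic analytic systems with two degrees of freedom whose frequencies do not vanish simultaneously.

The known results concern $\frac12|y|^2+\varepsilon f(x)$ with $f$ in a generic class. This class is defined by lower bounds on infinitely many Fourier coefficients and by Morse conditions.

* Biasco and Chierchia [BC1, Theorem A] stated, with a sketch of proof, the bound $\exp(-c\varepsilon^{-a})$ on $r\le|y|\le R$, for a small unspecified $a<1/6$.
* In [BC2, Corollaries 1.1 and 1.2 of the arXiv version] they proved the bound $\exp(-c\varepsilon^{-(1-a)/24})$ on $\varepsilon^{a/2}<|y|<1$, for $0<a<1$. They also proved the bound $O(\varepsilon|\log\varepsilon|^{26})$ on $|y|<1$, and its analogue in higher dimension.

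Barbieri, Biasco, Chierchia and Zaccaria [BBCZ] outline an extension of [BC2] to $h(y)+\varepsilon f(x)$ with $h$ convex and $f$ generic.

### New results

**Theorem 1.** *Let $D\subset\mathbb R^2$ be compact and $s>0$. Let $h$ be real analytic on $D_s$, with*
$$\det\begin{pmatrix}h''&h'\\ (h')^T&0\end{pmatrix}\neq0\quad\text{on }D.\tag{1}$$
*There are $c,C>0$, depending only on $h,D,s$, with the following property. For every real-analytic $f$ with $|f|\le1$ on $D_s\times\mathbb T^2_s$, and every $\varepsilon>0$, the non-torus set of $h(y)+\varepsilon f(y,x)$ satisfies*
$$\operatorname{meas}\big(\mathcal N\cap(D\times\mathbb T^2)\big)\le Ce^{-c/\sqrt\varepsilon}.$$
*For $\varepsilon\le c$, the same bound holds for the Liouville measure on every energy level.*

Condition (1) holds, for example, whenever $h''>0$ and $h'\ne0$.

**Corollary 2.** *Let $f$ be real analytic with $|f|\le1$ on $\mathbb T^2_s$. For all $\varepsilon>0$ and $r\ge0$, the non-torus set of $\frac12|y|^2+\varepsilon f(x)$ in $\mathbb R^2\times\mathbb T^2$ satisfies*
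$$\operatorname{meas}\big(\mathcal N\cap\{|y|\ge r\}\big)\le C\varepsilon\, e^{-cr/\sqrt\varepsilon},$$
*with $c,C$ depending only on $s$.*

These results improve on [BC1, BC2, BBCZ] in the following ways.

* The exponent is raised to $1/2$.
* Genericity is removed, and the constants are uniform in $f$.
* The perturbation may depend on the actions, and the bound holds on each energy level.
* The case $r=0$ of Corollary 2 gives $O(\varepsilon)$ with no logarithm.

The exponent $1/2$ is that of separatrix splitting. The Hamiltonian $y_2+\frac12y_1^2-\varepsilon(\cos x_1+\sqrt\varepsilon\,y_1\cos x_2)$ satisfies (1) and is a rapidly forced pendulum. Its separatrices split by an angle $\exp(-(\frac\pi2+o(1))/\sqrt\varepsilon)$ [DS]. So $1/2$ is the natural limit of any construction that discards the stochastic layers. We claim no lower bound on $\operatorname{meas}\mathcal N$ itself, since those layers may contain further tori.

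### Method

As in [BC1, BC2], we average near each resonance, bound the set where the averaged system has small twist, and apply the KAM theorem. Two things are different.

First, we treat each gap of the classical KAM set in coordinates adapted to one of its boundary tori. (Normalising around KAM tori is an idea used in [MG].) Every resonance, of any order, then becomes a slow system with the same small parameter $\lambda\asymp\sqrt\varepsilon$.

Second, we allow an arbitrary averaged potential. If its oscillation is $e^{-d}$, we show that the twist vanishes to order at most $e^{o(d)}$, in a quantitative sense. Such a potential also makes the motion slower, so a second averaging leaves a remainder $\exp(-ce^{d/8}/\lambda)$. This gain outweighs the degeneracy of the twist.

## 2. Two classical tools

Time-dependent Hamiltonians are $2\pi$-periodic in $t$. Their tori and measures are taken in the extended phase space. Put
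$$\mathcal D_\alpha=\{\omega\in\mathbb R:\ |k\omega-l|\ge\alpha k^{-2}\text{ for all }k\ge1,\ l\in\mathbb Z\}.$$

Let $A\ge2$, and let $Y$ be a compact interval of length at most $A$. We say that $h(y)+f(y,x,t)$ is *of type $(A,\mu)$ over $Y$* if it is real analytic on $Y_{1/A}\times\mathbb T^2_{1/A}$, with $|h|\le A$ and $|f|\le\mu$ there, and $|h''|\ge1/A$ on $Y$.

**Proposition 3 (KAM).** *There are absolute constants $b,b'$ such that the following holds for Hamiltonians of type $(A,\mu)$ over $Y$.*

*(i) Let $A^{2b}\sqrt\mu\le\alpha\le A^{-b}$. For each $\omega\in\mathcal D_\alpha\cap h'(Y)$ there is a KAM torus*
$$x=\theta+u_\omega(\theta,t),\qquad y=(h')^{-1}(\omega)+v_\omega(\theta,t),\qquad\dot\theta=\omega .$$
*On $\mathbb T^2_{1/(4A)}$ one has*
$$|u|+\alpha\operatorname{Lip}_\omega u\le A^b\sqrt\mu/\alpha,\qquad |v|+\alpha\operatorname{Lip}_\omega v\le A^b\sqrt\mu .$$

*(ii) If $\mu\le A^{-b'}$, then $\operatorname{meas}(\mathcal N\cap(Y\times\mathbb T^2))\le\mu^{1/10}$.*

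Part (i) is [P, Theorem A] with $\tau=2$ and $r=\sqrt\mu$. One adds an action conjugate to $t$, expands $h$ at $(h')^{-1}(\omega)$, and keeps the frequency vectors $(\omega,1)$. The perturbation does not depend on the added action, so $\dot t=1$ on these tori.

For (ii), take $\alpha=\mu^{1/8}$. The map from unperturbed to perturbed tori then differs from the identity by at most $A^{C}\mu^{1/4}$ in the Lipschitz norm. It therefore extends to a bi-Lipschitz homeomorphism close to the identity, and the uncovered measure is at most $A^C\alpha$.

Let $\mathcal U(r,s)=\{p\in\mathbb C:|p|<r\}\times\mathbb T_s$.

**Lemma 4 (Neishtadt [N]).** *Let $s,\sigma\in(0,1]$. Let $K_0(p,q)$ and $R_0(p,q,t)$ be real analytic on $\mathcal U(20,s)\times\mathbb T_\sigma$, with $|K_0|\le10^3$ and $|R_0|\le\mu\le1$. For small $\lambda>0$ there is a real-analytic, $t$-periodic symplectic change of variables on $\mathcal U(10,s/2)\times\mathbb T_\sigma$, $O(\lambda)$-close to the identity, that transforms $\lambda(K_0+R_0)$ into $\lambda(K(p,q)+R)$ with*
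$$|K-K_0|\le2\mu,\qquad|R|\le\mu e^{-c_0/\lambda}.$$
*All constants depend only on $s$.*

*Proof.* Let $\bar R$ be the time average of $R$. Use the time-one map of $\lambda\int_0^t(R-\bar R)\,dt$, with $t$ frozen. At the cost of shrinking the $(p,q)$-domain by $\rho$, it replaces $K$ by $K+\bar R$, and $R$ by a remainder bounded by
$$C\lambda|R|\big(|\nabla K|/\rho+|R|/\rho^2\big).$$
One step with $\rho$ fixed gives $|R|\le C\lambda\mu$. Afterwards, each step with $\rho=C'\lambda$ and $C'$ large halves $|R|$, while $\nabla K$ stays bounded. There is room for $c/\lambda$ such steps. ∎

## 3. Uniform non-isochronicity

Fix $r_0\in(0,1]$. Let $I$ be a compact interval with $1\le|I|\le20$. Let $V$ be real analytic on $I_{r_0}$, with
$$|V|\le1,\qquad \operatorname{osc}_IV\ge e^{-d}.$$
In this section constants depend only on $r_0$, and $d\ge d_0(r_0)$ is large.

A *well* at energy $E_0$ is an interval $(a,b)\subset I$ such that:

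* $V<E_0$ on $(a,b)$ and $V(a)=V(b)=E_0$;
* $V'(a)V'(b)\neq0$;
* $V$ has critical points in $I$ on both sides of $[a,b]$.

For $E$ near $E_0$ put $T(E)=\int_{a(E)}^{b(E)}(E-V)^{-1/2}dq$, where $a(E),b(E)$ are the nearby solutions of $V=E$.

**Theorem 5.** *There is $C$ such that, with $M=M(d)=\exp(Cd/\log\log d)$, every well satisfies*
$$\max_{1\le n\le M}\frac{|T^{(n)}(E_0)|}{n!}\ge e^{-M}.$$

No Morse condition is assumed, and $E_0$ may be arbitrarily close to critical values.

The idea of the proof is as follows. If $T$ were almost constant, Abel inversion would force the width of the well to grow at least like the square root of the energy. Unless the well is almost a parabola, its width grows at most like the cube root.

We subtract a constant from $V$ so that $E_0=0$; now $|V|\le2$. We write $[F]_n$ for the $n$-th Taylor coefficient of $F$ at $0$.

### 3.1. Polynomial-like behaviour and propagation of smallness

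**Lemma 6.** *Let $J\subset I$ be an interval, $x\in J$, and $\omega=\operatorname{osc}_JV$.*

*(a) $|V-V(x)|\le e^{Cd}\omega$ on $J_{c|J|}$. For every interval $J'\subset J$, $\operatorname{osc}_{J'}V\ge\big(|J'|/(2|J|)\big)^{Cd}\omega$.*

*(b) There is a real polynomial $P$ of degree at most $Cd$ with $|V-P|\le e^{-2d}\omega$ on $J_{c|J|}$.*

*(c) $|V-V(x)|\le C\omega$ on $J_{|J|/d^2}$.*

*Proof.* Let $m(x,r)=\max_{|z-x|\le r}|V(z)-V(x)|$. At some point of $I$ we have $|V'|\ge e^{-d}/20$. The three circles theorem, applied to $V'$ along a chain of boundedly many discs, gives $m(x,r_0/4)\ge e^{-Cd}$ for all $x\in I$. Since $\log m$ is convex in $\log r$,
$$m(x,2r)\le e^{Cd}m(x,r)\qquad(r\le r_0/4).\tag2$$
Suppose $[x-r,x+r]\subset I$. Apply the two-constants theorem in the disc of radius $2r$ slit along this segment. With (2) it gives
$$m(x,2r)\le e^{Cd}\operatorname{osc}_{[x-r,x+r]}V.\tag3$$

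Cut $J$ into a fixed number of equal pieces of half-length $r\le r_0/4$. Then (3) gives the first part of (a).

If $|x'-x|\le r$, then $m(x',r)\le2m(x,2r)$. So (2) gives $\omega\le e^{Cd}m(x,r)$ for every $x\in J$. Iterating (2) at the midpoint of $J'$ and then using (3) gives the second part of (a).

Part (b), with a smaller $c$, follows from (a) by truncating the Chebyshev series on $J$. Part (c) follows from (b) and Bernstein's growth inequality, which bounds a polynomial of degree $n$ on $J_{|J|/d^2}$ by $(1+C/d)^n$ times its maximum modulus on $J$. ∎

For $2\le L\le e^d$ put
$$\ell(L)=\frac{d}{\log(2+d/\log L)}.$$

**Lemma 7.** *Let $V$ be monotone on $J\subset I$, with $V(J)=[w_0,w_1]$ and $0<2w_0\le w_1\le Lw_0$. Fix a small $\kappa>0$. Call a disc centred at $x\in J$ admissible if its radius is at most $\kappa|J|$ and $|V-V(x)|\le\kappa V(x)$ on it.*

*Let $\Phi$ be holomorphic with $|\Phi|\le1$ on the union of the admissible discs. If $|\Phi|\le e^{-N}$ on $J\cap\{V\le2w_0\}$, then*
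$$|\Phi|\le\exp\big(-Ne^{-C_\kappa\ell(L)}\big)\quad\text{on }J.$$

*Proof.* Take $P$ from Lemma 6(b), so that $|V-P|\le e^{-d}w_0$ on $J_{c|J|}$. Let $\mathsf D=\{|w-2w_1|<2w_1\}$, and let $\Omega$ be the component of $P^{-1}(\mathsf D)$ containing $J$. It is simply connected and symmetric about $\mathbb R$, so $J$ is a hyperbolic geodesic segment in $\Omega$.

Let $\varrho_\Omega,\varrho_{\mathsf D}$ be the hyperbolic densities. Put
$$\mathcal L=\int_J\varrho_\Omega\,dx,\qquad \mathcal L'=\int_J\varrho_{\mathsf D}(P)|P'|\,dx\le 2\int_J\frac{|P'|}{P}\,dx\le C\log L .$$
The last bound uses the monotonicity of $V$ and Cauchy's estimate for $P'-V'$.

We claim that for $x\in J$,
$$\log\frac{\varrho_\Omega(x)}{\varrho_{\mathsf D}(P(x))|P'(x)|}\le\sum_{\zeta\in\Omega,\ P'(\zeta)=0}\log\coth\frac{\operatorname{dist}_\Omega(x,\zeta)}2 .\tag4$$
This is a reverse Schwarz–Pick inequality; compare [D]. To prove it, uniformise $\Omega$ and $\mathsf D$ so that $x$ and $P(x)$ go to $0$. Then $P$ becomes a finite Blaschke product fixing $0$. Its derivative has modulus at least $1$ on the unit circle, and Jensen's formula for the derivative gives (4).

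Integrate (4) along $J$ with respect to hyperbolic arc length. There are at most $Cd$ terms on the right, and each contributes at most $\int_{\mathbb R}\log\coth(|s|/2)\,ds<\infty$. By Jensen's inequality,
$$\mathcal L\log(\mathcal L/\mathcal L')\le Cd.$$
Considering separately the cases where $\mathcal L/\mathcal L'$ is larger or smaller than $(2+d/\log L)^{1/2}$, we obtain $\mathcal L\le C\ell(L)$.

Let $r(x)=c_\kappa\min(\operatorname{dist}(x,\partial\Omega),|J|)$. Since $\operatorname{Re}P>0$ on $\Omega$, the Schwarz lemma shows that the disc of radius $r(x)$ about $x$ is admissible when $c_\kappa$ is small. The function $r$ is 1-Lipschitz, and Koebe's theorem gives $\int_Jdx/r\le C_\kappa\ell(L)$.

Start at the endpoint of $J$ where $V=w_0$. There $|\Phi|\le e^{-N}$ on a radius of the disc, so $|\Phi|\le e^{-cN}$ on the concentric disc of half the radius. Now move along $J$ in steps of length $r(x)/10$. By the three circles theorem, each step at worst halves the exponent. There are at most $C_\kappa\ell(L)$ steps. ∎

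### 3.2. The two ends of a well

Let $U_b(x)=V(b+x)$ and $U_a(x)=V(a-x)$. For an end $e\in\{a,b\}$, define a length $\Delta_e$ and an energy $R_e$ by
$$U_e(\Delta_ex)=R_e\Big(x+\sum_{j\ge2}u_jx^j\Big),\qquad\sup_{j\ge2}|u_j|^{1/(j-1)}=\frac1{100}.$$
The derivative of the bracket is within $0.09$ of $1$ on $|x|\le4$. So $V$ has no critical point within $4\Delta_e$ of $e$, and that real neighbourhood of $e$ lies in $I$. Hence
$$R_e\le C,\qquad \Delta_e/R_e=1/|V'(e)|\ge c.\tag5$$

The inverse $x_e(w)$ of $U_e$ is holomorphic on $|w|\le3R_e$, and $|R_ex_e'/\Delta_e-1|\le0.1$ there. It continues as an increasing function on $[0,w_e^*]$, where $w_e^*>3R_e$ is the value of $U_e$ at its first positive critical point.

Fix a sufficiently small absolute constant $\gamma>0$. Call the end $e$ *harmonic* if $u_2>0$ and $|u_j|\le\gamma^{j-1}$ for all $j\ge3$.

**Lemma 8.** *If $e$ is not harmonic, then $x_e(w)\le Cd^2\Delta_e(w/R_e)^{1/3}$ for $R_e\le w\le w_e^*$.*

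*Proof.* Let $X=x_e(w)/\Delta_e$. Lemma 6(c) and Cauchy's estimate give $|u_j|(X/d^2)^j\le Cw/R_e$. If $|u_j|>\gamma^{j-1}$ for some $j\ge3$, the claim follows. Otherwise $u_2=-1/100$. The bracket then has negative derivative at $x=60$, so $X\le60$. ∎

A *Stieltjes function* is a function $\Sigma(w)=\int d\nu(t)/(w+t)$, with $\nu$ a finite positive measure on $(0,\infty)$. The following bounds hold for $\operatorname{Re}w>0$, because they hold for each kernel $1/(w+t)$.

* **(S1)** $|\Sigma(w)|\le(1+1/|w|)\,\Sigma(1/2)$.
* **(S2)** $|\Sigma(z)-\Sigma(w)|\le2\kappa\Sigma(w)$ if $w>0$ and $|z-w|\le\kappa w\le w/2$.
* **(S3)** If $\nu$ is supported away from $0$, then $|\Sigma(w)-\sum_{j<n}[\Sigma]_jw^j|\le|[\Sigma]_n||w|^n$.

Put $A_e(n)=\Delta_eR_e^{-n-3/2}$. The next lemma is a local form of Abel's classical inversion formula.

**Lemma 9.** *There are Stieltjes functions $\Sigma_a,\Sigma_b,\Sigma_0$ with the following properties.*

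*(i) The measure of $\Sigma_0$ is supported away from $0$. The measure of $\Sigma_e$ has total mass at most $C\Delta_eR_e^{-1/2}$, and gives mass at least $c\Delta_eR_e^{-1/2}$ to $(0,R_e]$.*

*(ii) $G_e=\Sigma_e-w^{-3/2}x_e$ extends holomorphically to $|w|<R_e$, and $|[G_e]_n|\le CA_e(n)$.*

*(iii) $G=G_a+G_b+\Sigma_0$ satisfies $|[G]_n|\le|[T]_{n+1}|$ for all $n\ge0$.*

*Proof.* Let $\nu$ be the image of the measure $dq/(\pi\sqrt{-V})$ on $(a,b)$ under $t=-V(q)$. Write $\nu=\nu_a+\nu_b+\nu_0$, where
$$d\nu_e=\frac{x_e'(-t)\,dt}{\pi\sqrt t}\quad\text{on }(0,R_e)$$
comes from the piece of the well adjacent to $e$. The rest, $\nu_0$, is positive and supported away from $0$. Let $\sigma_a,\sigma_b,\sigma_0$ be the corresponding Stieltjes functions. Put $g_e=\sigma_e-w^{-1/2}x_e'$ and $g_0=\sigma_0$.

Similarly $T=T_a+T_b+T_0$, where
$$T_e(E)=\int_{-E}^{R_e}\frac{x_e'(-t)\,dt}{\sqrt{E+t}},\qquad T_0(E)=\pi\int\frac{\sqrt t\,d\nu_0(t)}{\sqrt{E+t}}.$$

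For integers $j\ge0$ we have
$$\frac1\pi\int_0^1\frac{(-t)^jdt}{\sqrt t\,(w+t)}-w^{j-1/2}=\frac1\pi\sum_{n\ge0}\frac{(-1)^{j+n}w^n}{j-n-\frac12},$$
$$\int_{-E}^1\frac{(-t)^jdt}{\sqrt{E+t}}=\sum_{n\ge0}\binom{-1/2}{n}\frac{(-1)^jE^n}{j-n+\frac12}.$$
The first identity follows by induction on $j$. For the second, the left side $F$ is analytic at $0$ and satisfies $(j+\frac12)F-EF'=(-1)^j(1+E)^{-1/2}$.

Scale so that $\Delta_e=R_e=1$. The Taylor coefficients of $x_e'$ then have bounded absolute sum. Summing the identities against them shows that $g_e$ is holomorphic on $|w|<R_e$, that $|[g_e]_n|\le CA_e(n)$, and that
$$[T_e]_{n+1}=\pi(-1)^n\binom{-1/2}{n+1}[g_e]_n .$$
The same relation holds between $T_0$ and $g_0$, by direct expansion.

Finally put $\Sigma_\bullet(w)=\int_0^1\sqrt s\,\sigma_\bullet(sw)\,ds$. This is the Stieltjes function of the image of $s^{-1/2}ds\,d\nu_\bullet(t)$ under $(s,t)\mapsto t/s$, which gives (i). The same averaging operator sends $w^{-1/2}x_e'$ to $w^{-3/2}x_e$, and divides the $n$-th Taylor coefficient by $n+\frac32$. Since $|\binom{-1/2}{n+1}|\ge1/(2n+3)$, (ii) and (iii) follow. ∎

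The conclusions of Lemmas 6–9 are invariant under changes of the units of length and energy. We use this freely in the next two lemmas.

### 3.3. Continuing an approximate formula for the width

**Lemma 10.** *There is $C_1\ge1$ with the following property. Let $\mathcal E$ be a set of one or two non-harmonic ends. Choose units so that $\min_{\mathcal E}R_e=\max_{\mathcal E}\Delta_e=1$. Let $B\ge d$ and $10\le L\le e^{d/2}$, and suppose that $R_e\le L$ and $\Delta_e\ge e^{-B}$ for $e\in\mathcal E$.*

*Let $S$ be real analytic with $|S|\le e^B$ on $\{\operatorname{Re}w>0,\ |w|<2L\}$. If $\mathcal E$ has two elements, assume also that $w^{-3/2}S$ is a Stieltjes function. Suppose that*
$$\Big|S-\sum_{\mathcal E}x_e\Big|\le e^{-N}\ \text{ on }[\tfrac14,\tfrac12],\qquad N\ge Be^{C_1\ell(L)}.$$
*Then $w_e^*>L$ for $e\in\mathcal E$, and $|S-\sum_{\mathcal E}x_e|\le1$ on $[1,L/2]$.*

*Proof.* Let $w_1=\min(L,\min_{\mathcal E}w_e^*)\ge3$ and $\tau=e^{-10B}$. Lemmas 8 and 6(c) give
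$$e^{-2B}\le x_e(\tfrac14)\le x_e(w_1)\le e^B,\qquad|U_e'|,|U_e''|\le e^{5B}\ \text{ on }[0,x_e(w_1)].\tag6$$
Take $C_1$ so large that $Ne^{-C_\kappa\ell(4L)}\ge Bd^2$, where $\kappa$ is the small constant used below. We first prove
$$\Big|S-\sum_{\mathcal E}x_e\Big|\le\tau^2\quad\text{on }[\tfrac14,w_1-\tau].\tag7$$

*One end.* Put $\Phi(z)=S(U_e(z))-z$ and $J=[x_e(\frac14),x_e(w_1)]$. On admissible discs $|\Phi|\le e^{CB}$. Lemma 7, applied to $e^{-CB}\Phi$, gives (7).

*Two ends.* Label the ends $1,2$ so that $x_1(w_1)\le x_2(w_1)=:X$. Put $\xi=S-x_1$. Let $w'\in[\frac12,w_1-\tau]$ be maximal such that $|\xi-x_2|\le\tau^2$ on $[\frac14,w']$. By (6), on this interval $0\le\xi\le X$, and hence $S\le2X$. Consider
$$\Phi(z)=U_2\big(S(U_1(z))-z\big)-U_1(z),\qquad J=[x_1(\tfrac14),x_1(w')].$$

By (S2), on admissible discs the argument of $U_2$ is within $C\kappa X$ of $[0,X]$. For small $\kappa$, Lemma 6(a) shows that $\Phi$ is holomorphic there and bounded by $e^{CB}$. On the part of $J$ where $U_1\le\frac12$, (6) gives $|\Phi|\le e^{5B-N}$. Lemma 6(a) and Lemma 7 now give
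$$\Big(\frac{|\xi(w')-x_2(w')|}{2X}\Big)^{Cd}\le\big|U_2(\xi(w'))-U_2(x_2(w'))\big|=|\Phi(x_1(w'))|\le e^{CB-Bd^2}.$$
For large $d$ this implies $|\xi(w')-x_2(w')|<\tau^2$. By maximality, $w'=w_1-\tau$, and (7) follows.

Now suppose that $w_1=w_e^*$ for some $e\in\mathcal E$. Then $U_e'$ vanishes at $x_e(w_1)$, and (6) gives $(U_e')^2\le2e^{5B}(w_1-U_e)$. So $\sum_{\mathcal E} x_e$ increases by at least $\frac12e^{-7.5B}$ on $[w_1-2\tau,w_1-\tau]$.

On the other hand, by (7) and Cauchy's estimate for $S'$, it increases there by at most $Ce^B\tau+2\tau^2\le Ce^{-9B}$. This is a contradiction. Hence $w_1=L<w_e^*$, and (7) finishes the proof. ∎

### 3.4. Wells without harmonic ends

Put
$$n_1=\lceil e^{3C_1d/\log d}\rceil,\qquad n_2=\lceil e^{3C_1d/\log\log d}\rceil,\qquad\Lambda=n_1^{30}.$$
For large $d$, the condition $N\ge Be^{C_1\ell(L)}$ of Lemma 10 holds in each of the following two situations:
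$$L=d^{14},\quad B=d,\quad N=n_1/2;\tag8$$
$$L\le d^{14}\Lambda,\quad B=n_1^2,\quad N=n_2/2.\tag9$$
Indeed, $\ell(L)\le2d/\log d$ in (8), and $\ell(L)\le2d/\log\log d$ in (9).

**Lemma 11.** *If neither end is harmonic, then $|[G]_n|\ge2^{-n_2}\min_eA_e(n)$ for some $0\le n\le n_2$.*

*Proof.* Suppose not. By Lemma 9(ii), $|[\Sigma_0]_n|\le C\max_eA_e(n)$ for $n\le n_2$. Let $F$ be the sum of $\Sigma_0$ and one or both of $G_a,G_b$. By (S3),
$$\Big|F(w)-\sum_{j<n}[F]_jw^j\Big|\le C\max_eA_e(n)\,|w|^n\qquad(n\le n_2),\tag{10}$$
provided that $\operatorname{Re}w>0$ and $|w|\le R_e/2$ for each end occurring in $F$.

Assume $R_a\le R_b$. Call an end $e'$ *negligible* if, with $e$ the other end,
$$A_{e'}(0)\le2^{-n_1}A_e(0)\quad\text{and}\quad A_{e'}(n_1)\le A_e(n_1).$$

**Case 1: an end $e'$ is negligible.** Take units $\Delta_e=R_e=1$, and let $F=G_e+\Sigma_0=G-G_{e'}$. The geometric sequence $2^{-j}A_{e'}(j)$ is at most $2^{-n_1}$ at $j=0$ and $j=n_1$, hence also in between. So (10) with $n=n_1$ gives
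$$|F|\le Cn_12^{-n_1}\le e^{-n_1/2}\quad\text{on }[\tfrac14,\tfrac12].$$

Put $S=w^{3/2}(\Sigma_e+\Sigma_0)$, so that $S-x_e=w^{3/2}F$. Lemma 10 applies with $\mathcal E=\{e\}$ and the parameters (8); the bound on $|S|$ follows from (S1). At $w=L/2$, Lemmas 9(i), 10 and 8 give
$$cw^{1/2}\le S(w)\le1+Cd^2w^{1/3}.$$
This is false for $L=d^{14}$ and large $d$.

**Case 2: no end is negligible, and $R_b\le\Lambda R_a$.** Then
$$(2\Lambda)^{-n_1}\le A_a(0)/A_b(0)\le2^{n_1}.$$
In units $R_a=\max_e\Delta_e=1$, it follows that $\Delta_e\ge e^{-n_1^2}$ for both ends. Also $A_e(n)\le1$, so (10) with $n=n_2$ gives $|G|\le C2^{-n_2}$ on $[\frac14,\frac12]$.

Put $S=w^{3/2}(\Sigma_a+\Sigma_b+\Sigma_0)$, so that $S-x_a-x_b=w^{3/2}G$. Using (S1) again, Lemma 10 applies with both ends, the parameters (9), and $L=d^{14}\Lambda$. At $w=L/2$ we get
$$c\sum_e\Delta_e(w/R_e)^{1/2}\le S(w)\le1+Cd^2\sum_e\Delta_e(w/R_e)^{1/3}.$$
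This is false, since $w/R_e\ge d^{14}/2$ for both ends.

**Case 3: no end is negligible, and $R_b>\Lambda R_a$.** Take units $\Delta_a=R_a=1$, and write $R=R_b$. We have $A_b(n_1)\le1$, since otherwise $a$ would be negligible. Hence $|G_b|\le CR^{n_1}$ on $|w|\le R/2$. Also $A_b(n_2)\le1$, so (10) gives $|G|\le C2^{-n_2}$ on $[\frac14,\frac12]$.

Let $F=G_b+\Sigma_0=G-G_a$. Its first $n_1$ Taylor coefficients are bounded by $C$. By (10),
$$|F(w)|\le Cn_1(1+|w|)^{n_1}\qquad(\operatorname{Re}w>0,\ |w|\le R/2).$$
Put
$$\Psi=\Sigma_a+\Sigma_0+G_b,\qquad S=w^{3/2}\Psi=x_a+w^{3/2}G.$$
Lemma 10 applies with $\mathcal E=\{a\}$, the parameters (9), and $L=8n_1^9$. Together with Lemma 8 it gives
$$|w\Psi(w)|\le Cd^2w^{-1/6}\qquad(1\le w\le L/2).\tag{11}$$

We eliminate $G_b$ by a divided difference. Let $w_i=n_1^7i^2$ for $1\le i\le n:=2n_1$, and define
$$\mathscr D\phi=\sum_ic_iw_i\phi(w_i),\qquad c_i=\prod_{j\ne i}\frac{w_j}{w_j-w_i}.$$
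Direct computation and partial fractions give
$$|c_i|=\frac{2\,(n!)^2}{(n-i)!\,(n+i)!}\le2,\qquad\mathscr D\Big(\frac1{w+t}\Big)=\prod_j\frac{w_j}{w_j+t}.$$
We now have three estimates.

* By (11), $|\mathscr D\Psi|\le Cd^2n_1^{-1/6}$.
* By positivity and Lemma 9(i), $\mathscr D(\Sigma_a+\Sigma_0)\ge c\prod_j(1+1/w_j)^{-1}\ge c'$.
* By Cauchy's formula on $|z|=R/2$, and since $R\ge L^3$,
$$|\mathscr DG_b|\le CR^{n_1+1}(4L/R)^{2n_1}\le CR\,(16R^{-1/3})^{n_1}.$$

The first and third bounds tend to $0$ as $d\to\infty$, uniformly in $R>\Lambda$. This contradicts the second. ∎

### 3.5. Proof of Theorem 5

If neither end is harmonic, Lemmas 11 and 9(iii) give $n\le n_2$ with
$$|[T]_{n+1}|\ge2^{-n_2}\min_e\frac{R_e^{-n-1/2}}{|V'(e)|}.\tag{12}$$
By (5), this is at least $e^{-Cn_2}$.

Now let $e$ be harmonic. On $|x|\le200$, the normalised $U_e$ equals $x+x^2/100+O(\gamma^2)$. So the well contains exactly one critical point $q_*$, a non-degenerate minimum, and $V_*:=V(q_*)$ satisfies $|V_*|\le26R_e$. Define $\Delta$ and $R$ by
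$$V(q_*+\Delta x)=V_*+R\Big(x^2+\sum_{j\ge3}v_jx^j\Big),\qquad\sup_{j\ge3}|v_j|^{1/(j-2)}=\frac1{100}.$$

Re-expand the normalised $U_e$ at $q_*$. By Cauchy's estimate, its coefficients of order $j\ge3$ are bounded by $\gamma^{-1}(4\gamma)^j$. Its quadratic coefficient is close to $1/100$. Hence $\Delta_e\le C\gamma\Delta$, and
$$z_0:=-V_*/R\le C\gamma^2<1,\tag{13}$$
where $C$ is absolute.

There is no critical point other than $q_*$ with $|x|\le4$, so this real interval lies in $I$. Therefore $R\le C$. Also $\Delta R^{-1/2}=(V''(q_*)/2)^{-1/2}\ge c$.

Let $x(\zeta)$ be the inverse of $\zeta=x(1+\sum_{j\ge3} v_jx^{j-2})^{1/2}$. Then
$$\phi(z):=\Delta^{-1}R^{1/2}\,T(V_*+Rz)=\int_{-\pi/2}^{\pi/2}x'(\sqrt z\sin\vartheta)\,d\vartheta$$
is holomorphic and bounded by $C$ on $|z|\le9$.

Consider the well around $q_*$ at $z=1$. It has no harmonic end, because the argument leading to (13) would then give $z<1$. Its ends satisfy $|V'(e)|\le CR/\Delta$ and $4\Delta_e\le|e-q_*|\le2\Delta$, hence $R_e\le CR$. By (12), some Taylor coefficient of $\phi$ at $1$, of order between $1$ and $n_2+1$, has modulus at least $e^{-Cn_2}$. Consequently
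$$\max_{|z-z_0|\le2}|\phi(z)-\phi(z_0)|\ge e^{-Cn_2}.$$

The $n$-th Taylor coefficient of $\phi$ at $z_0$ is $O(4^{-n})$. So one of these coefficients, of order between $1$ and $C'n_2$, has modulus at least $e^{-C''n_2}$. Since $R\le C$ and $\Delta R^{-1/2}\ge c$, the same holds for $T$ at $0$, with a larger $C''$.

In both cases the theorem holds with $M=Cn_2$. ∎

## 4. One resonance

In this section constants depend only on $s\in(0,1]$, and $\lambda,\sigma\in(0,1]$.

Suppose $K(p,q)$ is real analytic and close to $p^2/2$ on $\mathcal U(10,s')$. Then $\partial_pK=0$ has a unique solution $p_0(q)$ near $0$. We call $V(q)=K(p_0(q),q)$ the *potential* of $K$. It is real analytic on $\mathbb T_{s'}$, and $V(q)=\min_pK(p,q)$ for real $q$.

**Proposition 12.** *There are $\delta_1>0$, $d_0$ and $C_*\ge2$ with the following property. Let $K(p,q)$ and $R(p,q,t)$ be real analytic on $\mathcal U(10,s/8)\times\mathbb T_\sigma$, with $|K-p^2/2|\le\delta_1$ and $|R|\le\mu$. Let $V$ be the potential of $K$, and let $\mathcal N$ be the non-torus set of $\lambda(K+R)$. Let $0<\eta\le\min(\lambda,\sigma,\delta_1)$.*

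*(a) If $\mu\le\eta^{C_*}$, then $\operatorname{meas}(\mathcal N\cap\{|p|\le3,\ K>\max V\})\le C\sqrt\eta$.*

*(b) If $\operatorname{osc}V\ge e^{-d}$ with $d\ge d_0$, and $\mu\le\eta^{C_*M(d)^2}$, then $\operatorname{meas}(\mathcal N\cap\{|p|\le3\})\le C\sqrt\eta$.*

*Proof.* In case (a) put $M=1$ and consider only energies above $\max V$. In case (b) put $M=M(d)$. Only energies $E\le5$ matter.

**Step 1: the period function.** Write $K=V(q)+u^2/2$, with $u=p+O(\delta_1)$ analytic. Then $dp\wedge dq=\psi\,du\wedge dq$, where
$$\psi=\sum_j\psi_j(q)u^j=1+O(\delta_1)\qquad(|u|<6).$$
The period of a closed orbit of $K$ is $T=\oint\psi\,dq/u$. We claim that every component of a regular level $K=E_0$ satisfies
$$|T^{(n)}(E_0)|/n!\ge\eta^M\quad\text{for some }1\le n\le M.\tag{14}$$

If $E_0>\max V$, then $T'=\int_0^{2\pi}(u\psi_u-\psi)|u|^{-3}dq\le-c$, which gives (14).

If $E_0<\max V$, the orbit lies over an interval $(a,b)$. We lift this interval so that it lies between two maxima of $V$ in $[-2\pi,2\pi]$. We have $T=2\sum_j\int_a^b\psi_{2j}u^{2j-1}dq$, with $u=\sqrt{2(E-V)}$.

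Put $\mathcal Jg=V'\int_0^qg$. For $j\ge1$, integration by parts gives
$$\int_a^bg\,u^{2j-1}dq=(2j-1)\int_a^b(\mathcal Jg)\,u^{2j-3}dq.$$
Therefore
$$T=2\int_a^b\frac{W\,dq}{u},\qquad W=\sum_{j\ge0}(2j-1)!!\,\mathcal J^j\psi_{2j}.$$

On the rectangle $|\operatorname{Re}q|<10$, $|\operatorname{Im}q|<s/16$, we have $\|\mathcal J^j\|\le(C\delta_1)^j/j!$. Since $(2j-1)!!\le2^jj!$, the series converges and $W=1+O(\delta_1)$. Thus $Q=\int_0^qW$ is a holomorphic coordinate close to $q$, and
$$T=\sqrt2\int(E-V)^{-1/2}dQ.$$
Theorem 5, applied to $V$ as a function of $Q$, gives (14).

**Step 2: removing almost critical energies.** Call $E$ *bad* if $|V(q)-E|\le\eta^2$ for some real $q$ with $|V'(q)|\le\eta$, and *good* otherwise.

Cut $\mathbb T$ into $O(1/\eta)$ intervals of length at most $\eta$. On each interval containing a point with $|V'|\le\eta$, the function $V$ varies by $O(\eta^2)$. So the bad energies have measure $O(\eta)$. Since $K=V+u^2/2$, their preimage has area $O(\sqrt\eta)$. We discard it.

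**Step 3: action-angle variables.** Let $E_0$ be good. Then $|\nabla K|\ge c\eta$ on $\{|K-E_0|\le\eta^2/2\}$. This set is a union of at most $\eta^{-C}$ annuli. Its closed orbits have lengths and periods between $\eta^C$ and $\eta^{-C}$.

By the inverse function theorem, near each point of $\{K=E_0\}$ energy and flow time are holomorphic coordinates on a polydisc of radius $\eta^C$. These charts and their inverses have derivatives bounded by $\eta^{-C}$. An orbit is covered by a chain of at most $\eta^{-C}$ charts.

Each transition map translates the time coordinate by a real-analytic function of $E$, with derivative at most $\eta^{-C}$. These translations add along the chain. Hence, after increasing $C$:

* $T$ is holomorphic and bounded by $\eta^{-C}$ on $|E-E_0|\le\eta^C$;
* the action-angle chart is holomorphic, with values in $\mathcal U(10,s/8)$, on a complex neighbourhood of the orbit of width $\eta^C$.

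In this chart, $K$ is a function of the action with second derivative $-4\pi^2T'/T^3$.

**Step 4: small twist, and KAM.** By (14) and Cauchy's estimate, $|T^{(n)}|/n!\ge\eta^M/2$ on $|E-E_0|\le r:=\eta^{C_2M}$, if $C_2$ is large. Cover the good energies by $O(1/r)$ such intervals.

We use the following standard fact. If $j\ge1$ and $|g^{(j)}|\ge j!\,\beta$ on an interval, then
$$\operatorname{meas}\{|g|\le\theta\}\le2j(\theta/\beta)^{1/j}.$$
It follows by taking a divided difference at $j+1$ well-separated points of the sublevel set.

Take $g=T'$ and $\theta=\eta^{C_3M^2}$. If $n=1$, the sublevel set is empty. Otherwise apply the fact with $j=n-1$. For $C_3$ large, the orbits with $|T'|\le\theta$, over all the annuli, have total area at most $\eta$.

The remaining orbits are covered by at most $\eta^{-CM^2}$ sub-annuli, of energy width $\eta^C\theta$, on which $|T'|\ge\theta/2$. Since $\lambda,\sigma\ge\eta$, on each of them $\lambda(K+R)$ is of type $(\eta^{-CM^2},\mu)$ in action-angle variables. For $C_*$ large, Proposition 3(ii) applies. It leaves uncovered a total measure of at most $\eta^{-CM^2}\mu^{1/10}\le\eta$. ∎

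**Theorem 13.** *There are $\delta,c,C>0$, depending only on $s$, with the following property. If $F$ is real analytic with $|F-p^2/2|\le\delta$ on $\mathcal U(20,s)\times\mathbb T_\sigma$, then the non-torus set of $\lambda F(p,q,t)$ satisfies*
$$\operatorname{meas}(\mathcal N\cap\{|p|\le2\})\le C\sigma^{-1}e^{-c/\lambda}.$$

*Proof.* Let $c_0$ be valid in Lemma 4 for both widths $s$ and $s/4$. Put
$$\mu=e^{-c_0/\lambda},\qquad\eta=\mu^{1/C_*}.$$
We may assume that $\lambda$ is small and $\sigma\ge\eta$, since otherwise the claim is trivial. It suffices to prove the bound $C\sqrt\eta$.

Lemma 4 transforms $\lambda F$ into $\lambda(K+R)$, with $|K-p^2/2|\le2\delta$ and $|R|\le\mu$. Let $V$ be the potential of $K$, and let $v=\operatorname{osc}_{\mathbb T}V=O(\delta)$.

Proposition 12(a) handles the region $\{K>\max V\}$. The remaining region lies in $\{|p-p_0(q)|\le C\sqrt v\}$. If $v\le\eta$, we discard it and are done.

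Suppose $v>\eta$. Write $v=e^{-d}$ and $\rho=v^{1/8}$. Choosing $\delta$ small makes $d$ as large as we wish. By the three lines theorem, $|V-V(0)|\le\sqrt v$ on $\mathbb T_{s/4}$.

The substitution $p=p_0(q)+\rho P$ gives the Hamiltonian $\lambda\rho(K_1+R_1)$, where
$$K_1=\rho^{-2}(K-V(0)),\qquad R_1=\rho^{-2}R.$$
On $\mathcal U(20,s/4)$ we have $|K_1-P^2/2|\le v^{1/4}+C\delta$. The potential of $K_1$ has oscillation $\rho^{-2}v$. The region still to be treated lies in $|P|\le1$.

Apply Lemma 4 again, with $\lambda\rho$ in place of $\lambda$. We obtain $\lambda\rho(K_2+R_2)$, with
$$|K_2-K_1|\le2\rho^{-2}\mu,\qquad|R_2|\le e^{-c_0/(\lambda\rho)}=\eta^{C_*/\rho}.$$
Since $\mu\le\eta^2\le\eta v$, we have $|K_2-P^2/2|\le\delta_1$. The potential of $K_2$ has oscillation at least $\rho^{-2}(v-4\mu)\ge e^{-d}$. Also $\lambda\rho\ge\lambda\eta^{1/8}\ge\eta$. Finally, for large $d$,
$$1/\rho=e^{d/8}\ge M(d)^2 .$$
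So Proposition 12(b) applies and gives the bound $C\sqrt\eta$. ∎

## 5. All resonances

**Theorem 14.** *If $H=h(y)+f(y,x,t)$ is of type $(A,\varepsilon)$ over $Y$, then*
$$\operatorname{meas}(\mathcal N\cap(Y\times\mathbb T^2))\le Ce^{-c/\sqrt\varepsilon},$$
*with $c,C$ depending only on $A$.*

*Proof.* We may assume that $\varepsilon$ is small. Apply Proposition 3(i) on a slightly larger interval, increasing $A$ if needed. Take $\alpha=C_0\sqrt\varepsilon$, with a large constant $C_0$ to be chosen.

The resulting tori are graphs $y=\Gamma_\omega(x,t)$. The bounds $\operatorname{Lip}_\omega v\le C$, $\operatorname{Lip}_\omega u\le C/\alpha$ and $|\partial_\theta v|\le C\alpha$ give
$$|\Gamma_\omega-\Gamma_{\omega'}|\le C|\omega-\omega'|.\tag{15}$$
By continuity in $\omega$, each point of $Y\times\mathbb T^2$ lies on one of these tori, or between the two tori corresponding to the endpoints of a gap of $\mathcal D_\alpha$.

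**The gaps.** Define the *order* of a gap as the least denominator $k$ of a fraction $l/k$ in it. A gap of order $k$ is a union of intervals $|\omega-l'/k'|<\alpha/k'^3$ with $k'\ge k$. Therefore, in our bounded frequency range,
$$\text{the gaps of order at least }k\text{ have total length at most }C\alpha/k.\tag{16}$$

**Coordinates in a gap.** Fix a gap of order $k$ containing $l/k$, and let $\omega$ be one of its endpoints. Write $u=u_\omega$ and $y^0=(h')^{-1}(\omega)+v_\omega$. Make the time-dependent symplectic change
$$x=\theta+u(\theta,t),\qquad y=y^0(\theta,t)+\frac{\xi}{1+\partial_\theta u}.$$
The torus $\xi=0$ is invariant, with $\dot\theta=\omega$ on it, and the change is affine in $\xi$. So the new Hamiltonian can be taken in the form
$$\tilde H=\omega\xi+O(\xi^2),\qquad\partial_\xi^2\tilde H=\frac{\partial_y^2H}{(1+\partial_\theta u)^2}.$$
By (15) and (16), the region between the two tori lies in $|\xi|\le C\alpha/k$. Moreover $|k\omega-l|\le C\alpha$.

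Let $m=h''((h')^{-1}(\omega))$, and let $\lambda=C'\alpha$ with $C'$ large. Put
$$t=k\tau,\qquad\theta=q+l\tau,\qquad\xi=\frac{\lambda}{km}\,p.$$
This is a $k$-fold covering of the extended phase space. The Hamiltonian becomes $\lambda F(p,q,\tau)$, where $F$ is $2\pi$-periodic in $q$ and $\tau$. The region of interest lies in $|p|\le1$, and
$$F|_{p=0}=0,\qquad\partial_pF|_{p=0}=\beta:=\frac{k\omega-l}{\lambda}\in[-1,1],\qquad\partial_p^2F=1+O(\lambda+C_0^{-1}).$$

Since $|l|\le Ck$, these relations hold on $\mathcal U(21,s)\times\mathbb T_\sigma$, with $s=s(A)$ and $\sigma=c/k$. Choose $C_0$ large and then $\varepsilon$ small. After translating $p$ by $\beta$ and adding a constant to $F$, Theorem 13 applies.

KAM tori of the covering system project to KAM tori. Indeed, by minimality a deck transformation either moves such a torus off itself or preserves it. In the latter case it commutes with the linear flow and acts as a translation.

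The volume element is $(\lambda/|m|)\,dp\,dq\,d\tau$. So this gap contributes at most $Cke^{-c/\lambda}$ to $\operatorname{meas}\mathcal N$.

**Summation.** There are at most $Ck$ gaps of order $k$. We use the last bound for the gaps of order at most $k_*$, and discard the others using (15) and (16). The total is at most
$$Ck_*^3e^{-c/\lambda}+C/k_*.$$
Take $k_*=e^{c/(4\lambda)}$. Since $\lambda=C'C_0\sqrt\varepsilon$, the theorem follows. ∎

**Proof of Theorem 1.** By adjusting $C$, we may assume that $\varepsilon$ is small. By (1), $h'\neq0$ on $D$. Cover $D$ by finitely many small boxes, on each of which one partial derivative of $h$, say $\partial_2h$, does not vanish.

On such a box, the implicit function theorem solves $h+\varepsilon f=E$ as
$$y_2=-h_E(y_1)-f_E(y_1,x_1,x_2),\qquad|f_E|\le C\varepsilon.$$
This holds on a complex neighbourhood whose size is independent of $E$, $f$ and $\varepsilon$. The quantity $|h_E''|$ equals the modulus of the determinant in (1) divided by $|\partial_2h|^3$, so it is bounded below.

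With $x_2$ as time, the motion on the energy level is governed by $h_E+f_E$. This Hamiltonian is of type $(A,C\varepsilon)$, with $A$ depending only on $h,D,s$. So Theorem 14 applies.

On each torus obtained, the original flow is an analytic time change of a Diophantine linear flow. Solving one cohomological equation conjugates it analytically to a linear flow with proportional frequencies. It is therefore a KAM torus of $h+\varepsilon f$.

The Liouville measure on the level is $dy_1\,dx_1\,dx_2/|\partial_{y_2}(h+\varepsilon f)|$, which has bounded density. This proves the bound on each energy level. Integrating over $E$ gives the bound in phase space. ∎

**Proof of Corollary 2.** Rescaling $y$ by $\rho$ turns $\{\rho\le|y|\le2\rho\}$ into $\{1\le|y|\le2\}$, and $\varepsilon$ into $\varepsilon/\rho^2$. By Theorem 1, the part of $\mathcal N$ over this annulus has measure at most $C\rho^2e^{-c\rho/\sqrt\varepsilon}$.

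Summing over $\rho=2^j\max(r,\sqrt\varepsilon)$, $j\ge0$, gives at most $C\varepsilon e^{-cr/(2\sqrt\varepsilon)}$. If $r<\sqrt\varepsilon$, we add the region $|y|\le\sqrt\varepsilon$, which has measure $O(\varepsilon)$. ∎
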